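\documentclass{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\ZZ{\mathbb{Z}}
\def\bC{\mathbf{C}}
\def\OO{\mathscr{O}}
\def\LL{\mathbb{L}}
\def\VV{\mathbb{V}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cY{\mathcal{Y}}
\def\tE{\widetilde{E}}
\def\tH{\widetilde{H}}
\def\tX{\widetilde{X}}
\def\tO{\widetilde{\Omega}}
\def\dR{\mathrm{dR}}
\def\HT{\mathrm{HT}}
\def\FF{\mathrm{FF}}
\def\rH{\mathrm{H}}
\def\OB{\mathscr{O}\mathbb{B}_{\dR}}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[subsection]
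\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{secnumber}[theorem]{}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\title{A non-algebraic period image in $p$-adic Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime. We construct a smooth proper rigid analytic surface over $\Qp$ that contains no curve, together with a de Rham $\Zp$-local system on it whose period map is everywhere immersive and whose geometric monodromy is Zariski dense in a form of $\SL_3$. It follows that the $p$-adic analogue of Griffiths' algebraicity theorem for compact period images fails in every dimension $\ge 2$. The cover trivializing the local system is perfectoid. We determine the image of its Hodge--Tate map to $\mathbb{P}^2$, which is not surjective.
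\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on complex and $p$-adic period maps}

\begin{secnumber}
Let $Y$ be a connected compact complex manifold carrying a polarized variation of $\ZZ$-Hodge structure, with underlying filtered connection $(\cD,\nabla,\Fil^{\bullet})$. The differential of the period map is the Kodaira--Spencer map
\begin{equation}\label{eq:KS}
\theta=\gr\nabla: T_Y\longrightarrow \bigoplus_i \mathcal{H}om(\gr^i\cD,\gr^{i-1}\cD).
\end{equation}
We say that the period map is \textit{immersive} if $\theta$ is injective on every fiber. In this case, Griffiths \cite{Gri70} showed that the line bundle
\begin{equation}\label{eq:Griffiths}
\Lambda=\bigotimes_i(\det\gr^i\cD)^{\otimes i}
\end{equation}
has positive curvature, so that $Y$ is projective. He conjectured that period images of quasi-projective varieties are always quasi-projective. After work of Sommese \cite{Som78}, this was proved by Bakker--Brunebarbe--Tsimerman \cite{BBT23}.

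The connected algebraic monodromy group of such a variation is semisimple when $Y$ is projective \cite{Del71}. Conversely, large semisimple monodromy forces algebraicity: a compact K\"ahler manifold with a generically large representation whose image is Zariski dense in a semisimple group is projective and of general type \cite{Zuo96,CCE15}.
\end{secnumber}

\begin{secnumber}
Let $K$ be a finite extension of $\Qp$, let $\bC$ be a complete algebraically closed extension of $K$, and let $Y$ be a geometrically connected smooth proper rigid space over $K$. The role of variations of Hodge structure is played by de Rham $\Zp$-local systems $\LL$ on $Y$ \cite{Sch13,LZ17}; see Howe--Klevdal \cite{HK26} for a study of this analogy and of the associated period maps. The filtered connection $\cD=\mathrm{D}_{\dR}(\LL)$ satisfies Griffiths transversality. Thus \eqref{eq:KS}, \eqref{eq:Griffiths} and the notion of an immersive period map make sense. The \textit{algebraic monodromy group} of $\LL$ is the Zariski closure of the image of $\pi_1(Y_{\bC})$.

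An immersive period map does not by itself imply algebraicity. For instance, the Kummer extension of $\Zp$ by $T_pA$ on a non-algebraic abeloid variety $A$ has an immersive period map. But its monodromy is unipotent, so it is the analogue of a mixed variation, and the same phenomenon occurs on complex tori. The $p$-adic form of the algebraicity problem is therefore the following.
\end{secnumber}

\begin{question}\label{q:intro}
Suppose that $\LL$ has an immersive period map and a semisimple algebraic monodromy group. Is $Y_{\bC}$ bimeromorphic to a projective variety? Is $\Lambda$ big?
\end{question}

Proper rigid curves are projective, so the algebraicity problem begins in dimension two. We do not know of a treatment of it in the literature. The familiar non-algebraic proper rigid spaces include abeloid varieties, Hopf surfaces \cite{Vos91,HL20} and torsors under Tate curves \cite{PZ26}. Their non-algebraic directions carry only abelian monodromy.

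\subsection{Main results: a non-algebraic period image and its Hodge--Tate map}

We answer both parts of Question~\ref{q:intro} in the negative. Let $D$ be the endomorphism algebra of the bundle $\OO(2/3)$ on the Fargues--Fontaine curve. It is a central division algebra of dimension $9$ over $\Qp$. We write $D^1$ for its group of elements of reduced norm one.

\begin{theorem}\label{t:main}
For every prime $p$, there exist a geometrically connected smooth proper rigid surface $X$ over $\Qp$ and a $\Zp$-local system $\LL$ of rank $9$ on $X$ with the following properties.

\textnormal{(i)} The local system $\LL$ is de Rham, its stalks at classical points are crystalline, and its Hodge filtration has jumps $0$ and $1$. The map
\[
T_X\otimes\gr^1\cD\longrightarrow\gr^0\cD
\]
induced by $\theta$ is an isomorphism. In particular, the period map is immersive.

\textnormal{(ii)} The image of $\pi_1(X_{\bC})$ is $D^1$, acting on $D$ by multiplication. In particular, the algebraic monodromy group is the form $\SL_1(D)$ of $\SL_3$.

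\textnormal{(iii)} The surface $X_{\bC}$ has no closed analytic subspace of dimension one. Every meromorphic function on a connected finite \'etale cover of $X_{\bC}$ is constant.

\textnormal{(iv)} For every $m\neq 0$, we have $\rH^0(X,\Lambda^{\otimes m})=\rH^0(X,\omega_X^{\otimes m})=0$, where $\omega_X$ is the canonical bundle.
\end{theorem}

Here is the idea of the proof. Let $E$ be an elliptic curve over $\Zp$ with supersingular reduction, and let $\cA$ be the quotient of its analytic universal vector extension by the $p$-power torsion. Multiplication by $p$ is an automorphism of $\cA$. It contracts $\cA$ onto a copy of $\tE=\varprojlim_p E$, and we set
\[
X=(\cA\smallsetminus\tE)/p^{3\ZZ}.
\]
The quotient $\cA/\tE$ classifies extensions of $\OO(1)$ by $\OO(1/2)$ on the Fargues--Fontaine curve. Every non-split extension is isomorphic to $\OO(2/3)$, and this produces $\LL$. The inclusion $\OO(1/2)\to\OO(2/3)$ is a point of a punctured perfectoid disc. The connectedness of this disc gives the monodromy. Its radius gives a positive harmonic function on $\cA\smallsetminus\tE$, which rules out curves.

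Several of these ingredients have a known origin. The presentation of $X$ in Proposition~\ref{p:proper} is modelled on the product formula for Newton strata of Mantovan and Caraiani--Scholze \cite{Man05,CS17}, with the proper space $\tE$ in place of an Igusa variety. Near classical points, $\LL$ is the usual local system on the admissible locus of a period domain \cite{RZ96,KL15}. The harmonic function plays the part of the imaginary part of the half-plane coordinate on Inoue's complex surfaces \cite{Ino74}.

Taking products, we obtain examples in all dimensions.

\begin{coro}\label{c:higher}
For every $p$ and every $n\ge 2$, there is a pair $(Y,\LL)$ as in Question~\ref{q:intro} such that $\dim Y=n$ and $Y_{\bC}$ is not bimeromorphic to a projective variety. If $n$ is even, one can arrange that $Y_{\bC}$ contains no curve.
\end{coro}

\begin{secnumber}
Let $\pi:\tX\to X_{\bC}$ be the pro-finite-\'etale $D^1$-cover trivializing $\LL$. As for Shimura varieties \cite{Sch15}, the Hodge--Tate filtration defines a diagram
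\[
\xymatrix{
\tX\ar[r]^-{\pi_{\HT}}\ar[d]_{\pi}&\mathbb{P}^2_{\bC}\\
X_{\bC}.&
}
\]
Here $\mathbb{P}^2$ parametrizes rank-one quotients of the fiber of $\OO(2/3)$ at the point $\infty$. A geometric point $y$ of $\mathbb{P}^2_{\bC}$ thus defines a subsheaf $\cP_y\subset\OO(2/3)$ of colength one.
\end{secnumber}

\begin{theorem}\label{t:HT}
\textnormal{(i)} The cover $\tX$ is a perfectoid space.

\textnormal{(ii)} The map $\pi_{\HT}$ is proper and $D^1$-equivariant, and $\pi_{\HT}^*\OO_{\mathbb{P}^2}(3)\simeq\pi^*\omega_X$.

\textnormal{(iii)} A geometric point $y$ lies in the image of $\pi_{\HT}$ if and only if $\cP_y\simeq\OO(1/2)\oplus\OO$. The map $\pi_{\HT}$ is not surjective.
\end{theorem}

The construction of $\pi_{\HT}$ and the proof of its properness follow Xu--Zhu \cite[\S~5.2]{XZ26}. They treat uniformizing representations on curves, for which the Hodge--Tate map is surjective.

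\subsection{Structure of the article}

In \S~\ref{s:prelim}, we collect the facts we need on the Fargues--Fontaine curve and on universal vector extensions. We construct $X$ in \S~\ref{s:surface}. In \S~\ref{s:local-system}, we construct $\LL$ and compute its period map and its monodromy. Theorem~\ref{t:main} and Corollary~\ref{c:higher} are proved in \S~\ref{s:proof}, and Theorem~\ref{t:HT} in \S~\ref{s:HT}.

\section{Preliminaries}\label{s:prelim}

\subsection{Vector bundles on the Fargues--Fontaine curve}

\begin{secnumber}
We regard rigid spaces as adic spaces, and also as sheaves for the $v$-topology on perfectoid spaces over $\Qp$. A \textit{geometric point} is a point with values in $\Spa(L,L^+)$, where $L$ is complete and algebraically closed and $L^+\subset L$ is an open bounded valuation subring.

For a perfectoid space $S$ over $\Qp$, let $\FF_S$ be the relative Fargues--Fontaine curve of $S^{\flat}$, and let $\infty:S\to\FF_S$ be its canonical Cartier divisor. An isocrystal $M$ over $\mathbb{F}_p$ defines a vector bundle on every $\FF_S$, whose completion along $\infty$ is $M\otimes_{\Qp}\mathbb{B}_{\dR}^+$. Slopes will always be those of the vector bundles. For a vector bundle $\mathcal{M}$, we denote by $\BC(\mathcal{M})$ the sheaf $S\mapsto\rH^0(\FF_S,\mathcal{M})$.
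\end{secnumber}

\begin{secnumber}\label{sss:facts}
We use the following results of Fargues--Fontaine \cite{FF18} and Kedlaya--Liu \cite{KL15}, in the form given in \cite[Chapter II]{FS21}.

\begin{enumerate}
\item[(a)] Vector bundles on $\FF_S$ satisfy $v$-descent in $S$ \cite[II.2.1]{FS21}. We may therefore speak of vector bundles on $\FF_Y$ for a rigid space $Y$.

\item[(b)] Over a geometric point, every vector bundle is a direct sum of the stable bundles $\OO(\lambda)$, $\lambda\in\mathbb{Q}$ \cite[II.2.14]{FS21}. We have $\OO(\infty)\simeq\OO(1)$, and $\Hom(\OO(\lambda),\OO(\lambda'))\neq0$ if and only if $\lambda\le\lambda'$.

\item[(c)] A bundle which is isomorphic to $\OO(\lambda)$ at every geometric point is $v$-locally isomorphic to $\OO(\lambda)$. If $\mathcal{M}$ is trivial at every geometric point, then $\BC(\mathcal{M})$ is a $\Qp$-local system and $\mathcal{M}=\BC(\mathcal{M})\otimes_{\Qp}\OO$ \cite[II.2.19, II.2.20]{FS21}.

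\item[(d)] For $S$ affinoid over $\bC$, we have $\rH^0(\FF_S,\OO(\lambda))=0$ if $\lambda<0$, and $\rH^1(\FF_S,\OO(\lambda))=0$ if $\lambda>0$ \cite[II.2.5]{FS21}.

\item[(e)] Let $\mathcal{H}$ be a one-dimensional formal group of height $n$ over $\overline{\mathbb{F}}_p$, with coordinate $T$. Over $\bC$, the sheaf $\BC(\OO(1/n))$ is the perfectoid open unit disc $(R,R^+)\mapsto\mathcal{H}(R^{\flat+})=R^{\flat\circ\circ}$, compatibly with the action of $\End(\OO(1/n))=\End(\mathcal{H})[1/p]$ \cite[II.2.5]{FS21}, \cite[Theorem 15.2.3]{SW20}.
\end{enumerate}
\end{secnumber}

\subsection{The universal vector extension of a supersingular elliptic curve}

\begin{secnumber}\label{sss:UVE}
We fix an elliptic curve over $\Zp$ with supersingular special fiber; such a curve exists for every $p$. We write $E$ for this curve and for its rigid generic fiber. Let
\[
0\to\mathbb{G}_a\to E^{\natural}\to E\to0
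\]
be its universal vector extension over $\Zp$. Let $G$ be the analytification of $E^{\natural}_{\Qp}$, put $N=\Lie G$, and let $\VV$ be the rigid analytic affine plane attached to $N$.

We need two open subgroups of $G$. The first is the generic fiber $G^+$ of the $p$-adic completion of $E^{\natural}$. It is quasi-compact, and it is an extension of $E$ by $\OO^+$. The second is the inverse image $G^0$ of the generic fiber $H\subset E$ of the formal group.

Since the reduction is supersingular, $H$ contains $E[p^{\infty}]$, and $[p]^{-1}(H)=H$. The logarithm of $H$ is \'etale and surjective with kernel $E[p^{\infty}]$, and the logarithm of $\mathbb{G}_a$ is the identity. Hence
\begin{equation}\label{eq:log}
\log:G^0\longrightarrow\VV
\end{equation}
is \'etale and surjective with kernel $G[p^{\infty}]$.
\end{secnumber}

\begin{secnumber}\label{sss:qlog}
Consider the sheaves $\tE=\varprojlim_pE$ and $\tH=\varprojlim_pH\subset\tE$. The space $\tE_{\bC}$ is perfectoid and connected, and its global functions are constant \cite{BG22}.

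For a strictly totally disconnected $S=\Spa(R,R^+)$, the sequence
\[
0\to R^+\to G^+(S)\to E(S)\to0
\]
is exact. As $R^+$ is $p$-adically complete and torsion-free, both $\varprojlim_pR^+$ and $\varprojlim^1_pR^+$ vanish. Thus $\varprojlim_pG^+\to\tE$ is an isomorphism. Its inverse, followed by the first projection, is a homomorphism
\[
s:\tE\longrightarrow G^+,\qquad s((x_n)_n)=\lim_{n}p^ny_n,
\]
where $y_n\in G^+$ is any lift of $x_n$. This construction goes back to Coleman \cite{Col84}. The \textit{quasi-logarithm} is
\[
q=\log\circ s:\tH\longrightarrow\VV.
\]

The space $N$ is the rational covariant Dieudonn\'e module of $E_{\mathbb{F}_p}[p^{\infty}]$. It defines a bundle $\cN$ of rank $2$ and slope $1/2$. By Scholze--Weinstein \cite[\S~3.2, Lemma 3.5.1, Theorem A]{SW13}, \cite[Theorem 15.2.3]{SW20}, there is an isomorphism
\begin{equation}\label{eq:SW}
\tH\xrightarrow{\ \sim\ }\BC(\cN)
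\end{equation}
under which $q$ is the restriction of sections to $\infty$. We identify these two sheaves. Since $\cN(-\infty)$ has slope $-1/2$, the map $q$ is injective.
\end{secnumber}

\section{Construction of the surface}\label{s:surface}

\subsection{Inverting $p$ on the universal vector extension}

\begin{lemma}\label{l:U}
For $m$ sufficiently large, $U=p^mG^+$ is a quasi-compact open subgroup of $G$, and $[p]:U\to U$ is an open immersion.
\end{lemma}

\begin{proof}
The group $G^+(\bC)[p^{\infty}]$ embeds in $E(\bC)[p^{\infty}]\simeq(\Qp/\Zp)^2$. If it were infinite, it would have a non-zero Tate module. We would then get a non-zero element $x\in T_pE\subset\tH(\bC)$ with $s(x)=0$, contradicting the injectivity of $q$. So this group is killed by $p^m$ for large $m$.

As $[p^m]$ is \'etale, $U$ is open and quasi-compact. A $p$-torsion geometric point of $U$ has the form $p^my$ with $y$ a $p$-power torsion point of $G^+$, and is therefore zero. Thus $[p]:U\to U$ is \'etale and injective on geometric points. Hence it is an open immersion.
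\end{proof}

\begin{secnumber}\label{sss:A}
We fix such a $U$ and define
\[
\cA=\varinjlim\bigl(U\xrightarrow{p}U\xrightarrow{p}\cdots\bigr)=\bigcup_{n\ge0}p^{-n}U.
\]
It is a smooth separated rigid group of dimension two over $\Qp$, on which $p$ acts as an automorphism.

Since $G/G^+=\OO/\OO^+$, every quasi-compact open subset of $G$ is carried into $U$ by a power of $p$. The inclusion $U\subset\cA$ therefore extends to an \'etale homomorphism $G\to\cA$ with kernel $G[p^{\infty}]$. It is surjective, because $[p]$ is surjective on $G$. In particular, the group of geometric points
\begin{equation}\label{eq:A-points}
\cA(L,L^+)=E^{\natural}(L)/E^{\natural}(L)[p^{\infty}]
\end{equation}
does not depend on $L^+$.

By \eqref{eq:log}, the map $G^0\to\cA$ induces an open immersion $\iota:\VV\to\cA$. Moreover, we have $\varprojlim_pU=\varprojlim_pG^+=\tE$. Hence $s$ takes values in $U$ and induces an isomorphism of sheaves
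\begin{equation}\label{eq:Sigma}
s:\tE\xrightarrow{\ \sim\ }\Sigma:=\bigcap_{n\ge0}p^nU\subset\cA.
\end{equation}
By the definition of $q$, we have $s=\iota\circ q$ on $\tH$.
\end{secnumber}

\begin{lemma}\label{l:presentation}
The homomorphism of sheaves
\[
\mu:\tE\times\VV\longrightarrow\cA,\qquad(x,v)\longmapsto s(x)+\iota(v),
\]
is surjective. Its kernel consists of the pairs $(-h,q(h))$ with $h\in\tH$.
\end{lemma}

\begin{proof}
Locally, a section of $\cA$ lifts to a section $g$ of $G$, and the image of $g$ in $E$ lifts to a section $x$ of $\tE$. Then $g-s(x)$ lies in $\mathbb{G}_a\subset G^0$. This proves the surjectivity.

Suppose that $\mu(x,v)=0$, where $x=(x_n)_n$. In $G$, the section $s(x)$ then lies in $G^0+G[p^{\infty}]=G^0$. Thus $x_0\in H$, and $x\in\tH$ since $[p]^{-1}(H)=H$. It follows that $\iota(q(x)+v)=0$, that is, $v=-q(x)$. The converse is clear.
\end{proof}

\subsection{The quotient by $p^3$}

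\begin{lemma}\label{l:closed}
The subset $|\Sigma|=\bigcap_n|p^nU|$ of $|\cA|$ is closed and stable under generization.
\end{lemma}

\begin{proof}
It is an intersection of quasi-compact open subsets. Hence it is pro-constructible and stable under generization, and it remains to check stability under specialization. Let $a\in\cA(L,L^+)$ be a geometric point whose image meets $|\Sigma|$. Its restriction to $\Spa(L,\OO_L)$ factors through every $p^nU$. By \eqref{eq:Sigma}, this restriction equals $s(x)$ for some $x\in\varprojlim_pE(L)=\tE(L,L^+)$. By \eqref{eq:A-points}, we have $a=s(x)$. So the whole image of $a$ lies in $|\Sigma|$.
\end{proof}

\begin{secnumber}\label{sss:Omega}
Let $\Omega\subset\cA$ be the open complement of $|\Sigma|$, and put $\VV^{\circ}=\iota^{-1}(\Omega)$. By Lemmas~\ref{l:presentation} and \ref{l:closed}, their geometric points are
\begin{equation}\label{eq:Omega-points}
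\begin{aligned}
\Omega(L,L^+)&=\cA(L,L^+)\smallsetminus s(\tE(L,L^+)),\\
\VV^{\circ}(L,L^+)&=(N\otimes L)\smallsetminus q(\tH(L,L^+)),
\end{aligned}
\end{equation}
and $\mu^{-1}(\Omega)=\tE\times\VV^{\circ}$. Let $\gamma$ be the automorphism of $\Omega$ given by multiplication by $p^3$.

Let $J=\tH\rtimes\delta^{\ZZ}$ be the semi-direct product in which $\delta h\delta^{-1}=p^3h$. It acts on $\tE\times\VV^{\circ}$ by
\begin{equation}\label{eq:J-action}
h\cdot(x,v)=(x-h,\,v+q(h)),\qquad\delta\cdot(x,v)=(p^3x,\,p^3v).
\end{equation}
\end{secnumber}

\begin{prop}\label{p:proper}
The quotient $X=\Omega/\gamma^{\ZZ}$ is a smooth proper rigid space of pure dimension two over $\Qp$, and $\Omega\to X$ is a local isomorphism. The map $\tE\times\VV^{\circ}\to X$ is a $J$-torsor.
\end{prop}

\begin{proof}
Let $W\subset\Omega$ be a quasi-compact open subset. By compactness of the constructible topology, there is an $a\ge0$ such that $W\subset p^{-a}U$ and $W\cap p^aU=\emptyset$. Hence
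\begin{equation}\label{eq:discontinuous}
\gamma^nW\cap W=\emptyset\qquad\text{for all but finitely many }n.
\end{equation}
In particular, $\gamma^{\ZZ}$ acts freely on $|\Omega|$. For $n\neq0$, the points $z$ and $\gamma^nz$ thus have distinct rank-one generizations, so they have disjoint neighborhoods. Together with \eqref{eq:discontinuous}, this shows that every point has a neighborhood disjoint from all its translates. Therefore $X$ exists as a rigid space and is locally isomorphic to $\Omega$.

The graphs of the $\gamma^n$ are closed in $\Omega\times\Omega$ and pairwise disjoint. They form a locally finite family by \eqref{eq:discontinuous}. Hence $X$ is separated. The subset $|U|\smallsetminus|p^3U|$ of $|\Omega|$ is quasi-compact and meets every orbit. Hence $X$ is quasi-compact. By \eqref{eq:A-points} and \eqref{eq:Omega-points}, the set
\[
X(L,L^+)=\Omega(L,L^+)/\gamma^{\ZZ}
\]
does not depend on $L^+$. So $X$ is proper by the valuative criterion \cite[\S~1.3]{Hub96}. The last assertion follows from Lemma~\ref{l:presentation}.
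\end{proof}

We will see in Corollary~\ref{c:monodromy} that $X$ is non-empty and geometrically connected.

\section{The local system and its monodromy}\label{s:local-system}

\subsection{Extensions of $\OO(1)$ by $\OO(1/2)$}

\begin{secnumber}\label{sss:Ev}
Put $F=N\oplus\Qp$ and $\cF=\cN\oplus\OO$. For $v\in\VV(S)$, let $\ell_v\subset F\otimes\OO_S=\infty^*\cF$ be the line generated by $(v,1)$. We define a vector bundle $\cE_v$ on $\FF_S$, with $\cF\subset\cE_v\subset\cF(\infty)$, by taking $\cE_v(-\infty)\subset\cF$ to be the inverse image of $\ell_v$:
\[
\cE_v(-\infty)=\{(n,f)\in\cN\oplus\OO\mid\infty^*n=(\infty^*f)\,v\}.
\]
The projection to the second factor gives an exact sequence
\begin{equation}\label{eq:extension}
0\to\cN\to\cE_v\to\OO(\infty)\to0.
\end{equation}
Its class is the image of $v$ under the boundary map in
\begin{equation}\label{eq:boundary}
\tH(S)\xrightarrow{q}\VV(S)\to\rH^1(\FF_S,\cN(-\infty))\to\rH^1(\FF_S,\cN).
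\end{equation}
In particular, \eqref{eq:extension} splits if and only if $v\in q(\tH(S))$.
\end{secnumber}

\begin{lemma}\label{l:stable}
A geometric point $v$ of $\VV$ lies in $\VV^{\circ}$ if and only if $\cE_v\simeq\OO(2/3)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Omega-points}, the point $v$ lies in $\VV^{\circ}$ if and only if \eqref{eq:extension} is non-split. This holds when $\cE_v$ is stable.

Conversely, suppose that $\cE_v\not\simeq\OO(2/3)$. As $\cE_v$ has rank $3$ and degree $2$, it has a summand $\OO(\lambda)$ of rank at most $2$ with $\lambda\ge2/3$. Then $\lambda\ge1$, so there is a non-zero map $\OO(\infty)\to\cE_v$. It does not factor through $\cN\simeq\OO(1/2)$. Its composition with the projection to $\OO(\infty)$ is thus a non-zero scalar, and \eqref{eq:extension} splits.
\end{proof}

\begin{secnumber}\label{sss:descent}
We let $J$ act on $\cF$ by
\begin{equation}\label{eq:J-on-F}
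h\cdot(n,f)=(n+fh,\,f),\qquad\delta\cdot(n,f)=(pn,\,p^{-2}f).
\end{equation}
These formulas respect the relation $\delta h\delta^{-1}=p^3h$. The element $h$ carries $\ell_v$ to $\ell_{v+q(h)}$, and $\delta$ carries $\ell_v$ to $\ell_{p^3v}$. In view of \eqref{eq:J-action}, the family $\cF\subset\cE_v$ over $\tE\times\VV^{\circ}$ is $J$-equivariant. By Proposition~\ref{p:proper}, it descends to an inclusion of vector bundles
\[
\cF_X\subset\cE\qquad\text{on }\FF_X.
\]

The group $\tH$ acts trivially on the outer terms of \eqref{eq:extension}, so this sequence descends to $\Omega$. The automorphisms \eqref{eq:J-on-F} have determinant one, so the identification
\begin{equation}\label{eq:det}
\det\cE=(\det\cN)(\infty)
\end{equation}
given by \eqref{eq:extension} descends to $X$. This is the reason for the exponent $3$ in the definition of $\gamma$.
\end{secnumber}

\begin{secnumber}\label{sss:L}
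Fix a three-dimensional isocrystal $P$ over $\mathbb{F}_p$ whose bundle $\cP$ is geometrically isomorphic to $\OO(2/3)$. By Lemma~\ref{l:stable} and \ref{sss:facts}(c),
\[
\LL_{\mathbb{Q}}=\BC(\mathcal{H}om(\cP,\cE))
\]
is a $\Qp$-local system of rank $9$ on $X$. Similarly,
\[
\mathbb{M}_{\mathbb{Q}}=\BC\bigl(\mathcal{H}om(\det\cP,(\det\cN)(\infty))\bigr)
\]
is a local system of rank one on $\Spa(\Qp,\Zp)$. It is a continuous Galois character, so it contains a lattice $\mathbb{M}$. Using \eqref{eq:det}, we define
\[
\LL=\{\phi\in\LL_{\mathbb{Q}}\mid\det\phi\in\mathbb{M}\}.
\]
Locally on $X_{\bC}$ for the $v$-topology, we have $\cE\simeq\cP$. Such an isomorphism identifies $\LL_{\mathbb{Q}}$ with $D$, and $\det$ with a non-zero multiple of the reduced norm. As $D$ is a division algebra, it identifies $\LL$ locally with a power of the maximal ideal of $\OO_D$. Thus $\LL$ is a $\Zp$-local system with $\LL[1/p]=\LL_{\mathbb{Q}}$. Its quotients $\LL/p^n$ are finite \'etale over $X$, by $v$-descent of finite \'etale maps \cite[\S~9]{Sch17}.
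\end{secnumber}

\subsection{The period map}

Let $\LL_0=\BC(\mathcal{H}om(\cP,\cE_v))$ be the local system on $\VV^{\circ}$ defined by the tautological point $v$, and let $\ell\subset F\otimes\OO_{\VV^{\circ}}$ be the line bundle generated by $(v,1)$.

\begin{lemma}\label{l:local-dR}
The local system $\LL_0$ is de Rham, and its stalks at classical points are crystalline. The associated filtered connection is $\cD_0=\Hom(P,F)\otimes\OO_{\VV^{\circ}}$, with the trivial connection and with
\[
\Fil^0\cD_0=\cD_0,\qquad\Fil^1\cD_0=\Hom(P,\ell),\qquad\Fil^2\cD_0=0.
\]
\end{lemma}

\begin{proof}
We have $\LL_0\otimes\OO=\mathcal{H}om(\cP,\cE_v)$. Work locally on the pro-\'etale site of $\VV^{\circ}$. Choose a generator $\xi$ of $\Fil^1\mathbb{B}_{\dR}^+$ and a lift $\tilde v\in N\otimes\mathbb{B}_{\dR}^+$ of $v$. Completion along $\infty$ gives
\[
\LL_0\otimes\mathbb{B}_{\dR}^+
=\Hom\bigl(P,\;F\otimes\mathbb{B}_{\dR}^++\xi^{-1}(\tilde v,1)\,\mathbb{B}_{\dR}^+\bigr).
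\]
Inverting $\xi$ and extending scalars, we get a canonical isomorphism
\[
\LL_0\otimes\OB=\Hom(P,F)\otimes\OB
\]
compatible with the connections. In $N\otimes\OB$, the difference $\tilde v-v$ lies in $N\otimes\Fil^1\OB=N\otimes\xi\Fil^0\OB$. Hence
\[
\LL_0\otimes\Fil^0\OB=\Hom\bigl(P,\;F\otimes\Fil^0\OB+\ell\otimes\Fil^{-1}\OB\bigr).
\]
The right-hand side is $\Fil^0(\cD_0\otimes\OB)$. Multiplying by powers of $\xi$, we see that the isomorphism is filtered. This means that $\LL_0$ is de Rham and associated with $\cD_0$ \cite[\S\S~7--8]{Sch13}.

Let $v$ be a classical point. Away from $\infty$, the trivial bundle $\LL_{0,v}\otimes\OO$ coincides, Galois-equivariantly, with the bundle of the isocrystal $\Hom(P,F)$. So $\LL_{0,v}\otimes\mathrm{B}_{\mathrm{cris}}\simeq\Hom(P,F)\otimes\mathrm{B}_{\mathrm{cris}}$ as Galois modules, and $\LL_{0,v}$ is crystalline; see \cite[Chapter 10]{FF18}.
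\end{proof}

\begin{lemma}\label{l:charts}
Every classical point of $X$ lies in the image of an \'etale map $c:\VV^{\circ}_{K}\to X$, with $K$ finite over $\Qp$, such that $c^*\LL_{\mathbb{Q}}\simeq\LL_0|_{\VV^{\circ}_K}$.
\end{lemma}

\begin{proof}
For a sufficiently large $K$, the point is the image of some $g\in G(K)$. Since $E$ has supersingular reduction, the image of $g$ in the special fiber of $E$ has order prime to $p$. It lifts to a point $x_0\in E(K)$ of order prime to $p$. The multiples $x_n=p^{-n}x_0$ of $x_0$ form a $K$-point $x$ of $\tE$. The point $s(x)$ is the unique torsion point of $G(K)$ above $x_0$, and $g-s(x)\in G^0(K)$.

Let $c$ be the composition of the open immersion $v\mapsto s(x)+\iota(v)$ with $\Omega_K\to X$. Its image contains the given point. It lifts to $\tE\times\VV^{\circ}$ by $v\mapsto(x,v)$, so $c^*\cE=\cE_v$.
\end{proof}

\begin{prop}\label{p:dR}
The local system $\LL$ satisfies Theorem~\ref{t:main}\textnormal{(i)}. Moreover, $\Lambda^{\otimes3}\simeq\omega_X^{\otimes3}$.
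\end{prop}

\begin{proof}
By Lemmas~\ref{l:local-dR} and \ref{l:charts}, the stalks of $\LL$ at classical points are de Rham. By the rigidity theorem of Liu--Zhu \cite[Theorems 1.5 and 3.9]{LZ17}, $\LL$ is de Rham, and the formation of $\cD=\mathrm{D}_{\dR}(\LL)$ commutes with pullback.

We check that the stalks are crystalline over their own fields of definition. A $K$-point of $X$ lifts to a point $a\in\Omega(K)$. Its class in
\[
\cA(\overline K)/\iota(\VV(\overline K))=E(\overline{\mathbb{F}}_p)
\]
is Galois-invariant. So the point $x$ in the proof of Lemma~\ref{l:charts} is defined over $K$, and $a=s(x)+\iota(v)$ with $v\in\VV^{\circ}(K)$. The stalk at $a$ is then $\LL_{0,v}$, which is crystalline.

On $\VV^{\circ}$, we have $\nabla(v,1)=(dv,0)$. So $\gr\nabla$ induces an isomorphism $T_{\VV^{\circ}}\otimes\ell\to(F\otimes\OO_{\VV^{\circ}})/\ell$. Applying $\Hom(P,-)$ and Lemma~\ref{l:charts}, we see that the map of vector bundles
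\[
T_X\otimes\gr^1\cD\to\gr^0\cD
\]
is an isomorphism at every classical point. It is therefore an isomorphism.

Here $\gr^1\cD$ has rank $3$ and determinant $\Lambda$. Taking determinants gives
\[
\omega_X^{\otimes-3}\otimes\Lambda^{\otimes2}\simeq\det\cD\otimes\Lambda^{-1}.
\]
By \eqref{eq:det}, $\det\LL_{\mathbb{Q}}=\mathbb{M}_{\mathbb{Q}}^{\otimes3}$ is pulled back from $\Spa(\Qp,\Zp)$. Hence $\det\cD=\mathrm{D}_{\dR}(\det\LL)$ is trivial, and the last assertion follows.
\end{proof}

\subsection{The monodromy}

In this subsection, all sheaves are taken over $\bC$.

\begin{secnumber}\label{sss:tau}
Fix a generator $\kappa:\det\cP\xrightarrow{\sim}(\det\cN)(\infty)$ of $\mathbb{M}$. Let $\pi:\tX\to X_{\bC}$ be the sheaf of isomorphisms $\phi:\cP\xrightarrow{\sim}\cE$ such that $\det\phi=\kappa$. The reduced norm $D^{\times}\to\Qp^{\times}$ is surjective and open. So $\pi$ is a $D^1$-torsor, and $\LL_{\mathbb{Q}}=\tX\times^{D^1}D$ over $X_{\bC}$. We put $\tO=\tX\times_X\Omega$.

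Let $\cY$ be the complement of the zero section in $\BC(\mathcal{H}om(\cN,\cP))$. As $\mathcal{H}om(\cN,\cP)\simeq\OO(1/6)$, it is a punctured perfectoid open unit disc, by \ref{sss:facts}(e). The inclusion $\cN\subset\cE$ is defined over $\Omega$, so we have a $D^1$-equivariant map
\[
\tau:\tO\longrightarrow\cY,\qquad\phi\longmapsto\phi^{-1}|_{\cN}.
\]
Since $\delta$ acts on $\cN$ by $p$, it satisfies
\begin{equation}\label{eq:tau-gamma}
\tau\circ\gamma=p^{-1}\tau.
\end{equation}
The sheaf $\tO$ is the quotient by $\tH$ of the sheaf of triples $(x,v,\phi)$, where $(x,v)\in\tE\times\VV^{\circ}$ and $\phi:\cP\xrightarrow{\sim}\cE_v$ has determinant $\kappa$. We let $\tE$ act on $\tO$ by translating $x$. The map $\tau$ is invariant under this action.
\end{secnumber}

\begin{prop}\label{p:torsor}
The map $\tau$ is an $\tE$-torsor. It is trivial over every affinoid perfectoid space $S\to\cY$.
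\end{prop}

\begin{proof}
The map $S\to\cY$ is a morphism $\alpha:\cN\to\cP$ on $\FF_S$ which is non-zero at every geometric point of $S$. We first examine $\alpha$ at such a point. A line bundle quotient of $\OO(1/2)$ has degree at least $1$, so it does not embed in $\OO(2/3)$. Thus $\alpha$ is injective. A rank-two subbundle of $\OO(2/3)$ has degree at most $1=\deg\cN$. Thus the image of $\alpha$ is saturated.

It follows that $\alpha$ is injective on every fiber over $\FF_S$. Its cokernel is therefore the line bundle $\det\cP\otimes(\det\cN)^{-1}$, which $\kappa$ identifies with $\OO(\infty)$. We obtain an extension
\begin{equation}\label{eq:alpha}
0\to\cN\xrightarrow{\alpha}\cP\to\OO(\infty)\to0.
\end{equation}
An isomorphism $\phi:\cP\to\cE_v$ satisfies $\phi^{-1}|_{\cN}=\alpha$ and $\det\phi=\kappa$ if and only if it is an isomorphism of extensions from \eqref{eq:alpha} to \eqref{eq:extension}. For a given $v$ there is at most one such $\phi$, because $\Hom(\OO(\infty),\cN)=0$.

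By \eqref{eq:boundary} and \ref{sss:facts}(d), such a $\phi$ exists for some $v_0\in\VV(S)$. This point lies in $\VV^{\circ}(S)$ by Lemma~\ref{l:stable}. After any base change, the points $v$ for which $\phi$ exists are those of $v_0+q(\tH)$. As $q$ is injective, we conclude that
\[
\tO\times_{\cY}S=\bigl(\tE\times(v_0+q(\tH))\bigr)/\tH\simeq\tE\times S.\qedhere
\]
\end{proof}

\begin{coro}\label{c:monodromy}
The spaces $\tO$, $\tX$, $\Omega_{\bC}$ and $X_{\bC}$ are non-empty and connected. The local system $\LL$ satisfies Theorem~\ref{t:main}\textnormal{(ii)}.
\end{coro}

\begin{proof}
The map $\tau$ has connected geometric fibers and admits sections over affinoid open subsets of $\cY$. So every locally constant function on $|\tO|$ comes from one on $|\cY|$. Since $\cY$ is non-empty and connected, so is $\tO$. The other three spaces are images of $\tO$.

The $D^1$-torsor $\tX$ being connected, its monodromy $\pi_1(X_{\bC})\to D^1$ is surjective. Finally, $D^1$ is Zariski dense in the connected group $\SL_1(D)$.
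\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{A positive harmonic function}

\begin{secnumber}\label{sss:psi}
Let $T$ be the coordinate on $\cY$ given by \ref{sss:facts}(e) with $n=6$. Its untilt $T^{\sharp}$ is an invertible function on $\cY$, and $|T^{\sharp}|<1$ at all rank-one points. We define a positive real-valued function on the rank-one points of $\tO$ by
\[
\psi=-\log|\tau^*T^{\sharp}|.
\]
An automorphism of the formal group $\mathcal{H}$ is a power series of order one over $\overline{\mathbb{F}}_p$, so it preserves $|T|$. The series $[p](T)$ has order $p^6$, so $p$ transforms $|T|$ into $|T|^{p^6}$.

The compact group $D^1$ acts on $\cY$ through $\End(\mathcal{H})^{\times}$. Hence $\psi$ descends to the rank-one points of $\Omega_{\bC}$. By \eqref{eq:tau-gamma},
\begin{equation}\label{eq:psi-gamma}
\psi\circ\gamma=p^{-6}\psi.
\end{equation}
\end{secnumber}

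\begin{lemma}\label{l:harmonic}
Let $W=\Spa(A,A^{\circ})$ be a connected smooth affinoid space over $\bC$ with a morphism to $\Omega_{\bC}$. There exist $u\in A^{\times}$ and $d\ge1$ such that the pullback of $\psi$ to $W$ is $-\frac1d\log|u|$.
\end{lemma}

\begin{proof}
Let $(A_i)_i$ be the direct system of the connected finite \'etale Galois covers of $A$ inside a fixed algebraic closure of its fraction field. The uniform completion $A_{\infty}$ of $\varinjlim A_i$ is perfectoid, and its spectrum $W_{\infty}$ is the inverse limit of the spectra $W_i$ of the $A_i$ \cite[Lemma 15.3]{Sch17}. The $D^1$-torsor $\tO$ has a section over $W_{\infty}$. The pullback of $\tau^*T^{\sharp}$ along this section is a unit $t\in A_{\infty}^{\times}$.

Choose $i$ and $t_i\in A_i$ such that $\|t_i-t\|<\|t^{-1}\|^{-1}$ for the spectral norm. Then $|t_i|=|t|$ at every point of $W_{\infty}$. Since $W_{\infty}\to W_i$ is surjective, $t_i$ is a unit and $\psi=-\log|t_i|$ on $W_i$. As $\psi$ comes from $W$, all Galois conjugates of $t_i$ have the same absolute value. We take for $u$ the norm of $t_i$ to $A$, and for $d$ the degree of $A_i$ over $A$.
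\end{proof}

\begin{prop}\label{p:no-curves}
Let $Z$ be a connected smooth projective curve over $\bC$. Every morphism $f:Z\to X_{\bC}$ is constant.
\end{prop}

\begin{proof}
We first show that the $\ZZ$-torsor $Z'=Z\times_X\Omega$ over $Z$ is trivial. Let $\Gamma$ be the skeleton of a semi-stable model of $Z$. It is a finite metric graph with $\rH^1(Z,\ZZ)=\rH^1(\Gamma,\ZZ)$. So $Z'$ comes from a $\ZZ$-covering $\Gamma'\to\Gamma$, and $\Gamma'$ is a skeleton of $Z'$.

We apply Lemma~\ref{l:harmonic} to the affinoid subsets of $Z'$. A unit on a closed disc has constant absolute value. Hence $\psi$ is constant on each open disc of $Z'\smallsetminus\Gamma'$. On a closed annulus, the absolute value of a unit is that of a monomial. Hence $\psi$ is affine on each edge of $\Gamma'$. On an affinoid neighborhood of a vertex, the outgoing slopes of $-\log|u|$ are the orders of a rational function on the residue curve, which is proper. Hence $\psi$ is continuous at each vertex, and its outgoing slopes along the edges of $\Gamma'$ add up to zero.

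For an oriented edge $e$ of $\Gamma'$, let $r(e)$ be the slope of $\psi$ along $e$ divided by the value of $\psi$ at the origin of $e$. By \eqref{eq:psi-gamma}, $r$ descends to the oriented edges of $\Gamma$. Summing over them vertex by vertex gives $\sum_er(e)=0$. On the other hand, consider an edge of length $l$, and let $a,b>0$ be the values of $\psi$ at the ends of one of its lifts. Its two orientations contribute
\[
\frac{b-a}{la}+\frac{a-b}{lb}=\frac{(a-b)^2}{lab}\ge0.
\]
All these contributions must vanish, so $\psi$ is constant on each connected component of $\Gamma'$. By \eqref{eq:psi-gamma}, no non-trivial power of $\gamma$ stabilizes a component. Thus $\Gamma'\to\Gamma$ is trivial.

Consequently, $f$ lifts to a map $f':Z\to\Omega_{\bC}\subset\cA_{\bC}$. As $Z$ is quasi-compact, $p^nf'$ takes values in $U_{\bC}\subset G_{\bC}$ for some $n$. Let $g:Z\to E_{\bC}$ be its composition with the projection. Then $g^*$ kills the non-zero class of $E^{\natural}$ in $\rH^1(E_{\bC},\OO)$. If $g$ were non-constant, the trace map would show that $g^*$ is injective. So $g$ is constant, and $p^nf'$ maps $Z$ to an affine line. Hence $p^nf'$ is constant. Since $p$ is an automorphism of $\cA$, the map $f$ is constant.
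\end{proof}

\subsection{Pluricanonical forms and end of the proof}

\begin{lemma}\label{l:functions}
Every analytic function $u$ on $\Omega_{\bC}$ is constant.
\end{lemma}

\begin{proof}
For $v\in\VV^{\circ}(\bC)$, the function $x\mapsto u(\mu(x,v))$ on $\tE_{\bC}$ is constant, by \ref{sss:qlog}. In particular, $u\circ\iota$ is invariant under translation by the $\Qp$-vector space $q(\tH(\bC))$. Its derivative in each direction $q(h)$ therefore vanishes.

These directions span $N\otimes\bC$ over $\bC$. Indeed, they surject onto $\Lie E\otimes\bC$, and $q(T_pE)$ is a non-zero subgroup of the one-dimensional kernel of this projection. Thus $du=0$ on $\iota(\VV^{\circ}_{\bC})$. By Corollary~\ref{c:monodromy}, this open subset is non-empty and $\Omega_{\bC}$ is connected. Hence $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:proper} and Corollary~\ref{c:monodromy}, $X$ is a geometrically connected smooth proper surface. Assertions (i) and (ii) are contained in Proposition~\ref{p:dR} and Corollary~\ref{c:monodromy}.

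(iii) The normalization of an irreducible proper rigid curve is a smooth projective curve. By Proposition~\ref{p:no-curves}, neither $X_{\bC}$ nor any of its finite \'etale covers contains a curve. A meromorphic function on such a cover has an empty polar divisor. It is thus analytic, and it is constant if the cover is connected.

(iv) Let $\eta$ be a non-zero invariant $2$-form on $\cA$, so that $\gamma^*\eta=p^6\eta$. A section of $\omega_X^{\otimes m}$ pulls back to $u\,\eta^{\otimes m}$ on $\Omega$, where $\gamma^*u=p^{-6m}u$. By Lemma~\ref{l:functions}, $u$ is constant, and hence zero if $m\neq0$. By Proposition~\ref{p:dR}, the cube of a section of $\Lambda^{\otimes m}$ is a section of $\omega_X^{\otimes3m}$, so it vanishes as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:higher}]
Let $B$ be a geometrically connected Shimura curve over a finite extension $K$ of $\Qp$, attached to an indefinite quaternion division algebra over $\mathbb{Q}$ and of sufficiently small level. The first cohomology of its universal abelian surface is a de Rham local system \cite[\S~8]{Sch13}. It has an immersive period map, and its algebraic monodromy group is a form of $\SL_2$.

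On $Y=X_K\times B^{n-2}$, we take the direct sum of the local systems pulled back from the factors. Its period map is immersive, and its algebraic monodromy group is the product of those of the factors. By Proposition~\ref{p:no-curves}, every irreducible curve in $Y_{\bC}$ lies in a fiber of the projection to $X_{\bC}$. If $Y_{\bC}$ were bimeromorphic to a projective variety, any two points of a dense Zariski open subset would lie on an irreducible curve. This is a contradiction. For even $n$, the same argument applies to $Y=X^{n/2}$, which contains no curve.
\end{proof}

\subsection{Comments}

\begin{secnumber}
Requiring a non-degenerate pairing does not change the answer to Question~\ref{q:intro}. The local system $\LL\oplus\LL^{\vee}(-1)$ has a perfect alternating pairing with values in $\Zp(-1)$. It still has an immersive period map and algebraic monodromy group $\SL_1(D)$.

The construction uses in an essential way the infinite cyclic covering $\Omega\to X$, along which $\cN$ is multiplied by the non-unit $p$. It therefore gives no information on Question~\ref{q:intro} for spaces with good reduction.
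\end{secnumber}

\section{Hodge--Tate map on the cover trivializing the local system}\label{s:HT}

\subsection{Construction of the map}

\begin{secnumber}\label{sss:HT}
We have $\cE/\cF_X=\infty_*\mathcal{Q}$ for a line bundle $\mathcal{Q}$ on the $v$-site of $X$. The Hodge--Tate filtration of $\LL$ is given by the surjection
\[
\LL\otimes\widehat{\OO}_X=\Hom(P,\infty^*\cE)\longrightarrow\Hom(P,\mathcal{Q}).
\]
Over $\tX$, the universal isomorphism $\phi$ yields a rank-one quotient
\[
P\otimes\OO=\infty^*\cP\xrightarrow{\ \phi\ }\infty^*\cE\longrightarrow\pi^*\mathcal{Q}.
\]
As in \cite[\S~5.2]{XZ26}, this quotient is classified by a map $\pi_{\HT}:\tX\to\mathbb{P}^2_{\bC}$ with $\pi_{\HT}^*\OO_{\mathbb{P}^2}(1)=\pi^*\mathcal{Q}$. It is equivariant for the action of $D^1$ on $\infty^*\cP$. For a geometric point $\phi$ of $\tX$ with image $y$, we have $\cP_y=\phi^{-1}(\cF_X)$.
\end{secnumber}

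\subsection{Proof of Theorem~\ref{t:HT}}

\begin{proof}
(i) By Proposition~\ref{p:torsor}, $\tO$ is covered by open subspaces $\tE_{\bC}\times_{\bC}S$, with $S\subset\cY$ affinoid perfectoid. These are perfectoid spaces. Since $\tO\to\tX$ is a surjective local isomorphism, $\tX$ is perfectoid.

(ii) The space $\tX$ is an inverse limit of finite \'etale covers of $X_{\bC}$, so it is proper over $\bC$. As $\mathbb{P}^2$ is separated, the graph of $\pi_{\HT}$ is closed, and $\pi_{\HT}$ is proper; this is the argument of \cite[\S~5.2]{XZ26}.

Over $\bC$, we trivialize the Tate twist $\infty^*\OO(\infty)$. The pullback of $\mathcal{Q}$ to $\tE\times\VV^{\circ}$ is then $\ell_v$. Its generator $(v,1)$ is $\tH$-invariant, so it trivializes $\mathcal{Q}$ over $\Omega_{\bC}$. By \eqref{eq:J-on-F}, pushing forward by $\gamma$ multiplies this generator by $p^{-2}$. It multiplies an invariant $2$-form on $\cA$ by $p^{-6}$. Hence $\mathcal{Q}^{\otimes3}\simeq\omega_X$ on the $v$-site of $X_{\bC}$.

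(iii) If $y$ lies in the image of $\pi_{\HT}$, then $\cP_y\simeq\cF\simeq\OO(1/2)\oplus\OO$. Conversely, suppose that $\cP_y\simeq\cN\oplus\OO$, and let $\alpha:\cN\to\cP_y\subset\cP$ be the inclusion of the first summand. By Proposition~\ref{p:torsor}, $\alpha=\tau(\phi)$ for some geometric point $\phi$ of $\tO$. Both $\cP_y$ and $\phi^{-1}(\cF_X)$ contain $\alpha(\cN)$ and have colength one at $\infty$. Each of them is therefore the inverse image of $\OO\subset\OO(\infty)$ in \eqref{eq:alpha}. Thus $y=\pi_{\HT}(\phi)$.

It remains to find a point outside the image. Let $K_3\subset D$ be a subfield of degree three over $\Qp$. It acts on $P\otimes\bC$ by commuting operators, so it stabilizes the kernel of some rank-one quotient $y$. Then $K_3$ acts on $\cP_y$. If $\cP_y\simeq\OO(1/2)\oplus\OO$, this action preserves $\OO(1/2)$ and induces a homomorphism of $\Qp$-algebras $K_3\to\End(\OO)=\Qp$. This is impossible, so $y$ is not in the image of $\pi_{\HT}$.
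\end{proof}

\end{document}
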